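\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\ee}{{\rm e}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\st}[2]{\medskip\noindent{\bf #1.} {\it #2}\medskip}

\begin{document}

\begin{center}
{\Large\bf Free Energy of the XXZ Chain at Arbitrary Temperature\\[1mm]
and the Riemann Problem on a Strip}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The thermodynamic Bethe ansatz equations of Gaudin, Takahashi and Suzuki are
proved to give the exact free energy of the spin $1/2$ XXZ chain for every
temperature, magnetic field and nonzero anisotropy. The proof covers
generalized Gibbs ensembles with finitely many local charges and makes no use of
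the string hypothesis. The equations are written as a chain of Riemann problems
on strips, for which a comparison principle holds. As an application, the law
$f=-J\ln2-T^2/(3J)+o(T^2)$ is established for the Heisenberg antiferromagnet.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The subject of this paper is the free energy per site $f$, at temperature $T$
and in the limit $N\to\infty$, of the periodic spin $1/2$ chain with the
Hamiltonian $JH-h\Sigma$, where
$$
H=\sum_{l=1}^N\Bigl(S^x_lS^x_{l+1}+S^y_lS^y_{l+1}
+\Delta\bigl(S^z_lS^z_{l+1}-\tfrac14\bigr)\Bigr),\qquad
\Sigma=2\sum_{l=1}^NS^z_l\ .
$$
Extending the method of Yang and Yang \cite{YY}, Gaudin \cite{G}, Takahashi
\cite{T1}, and Takahashi and Suzuki \cite{TS} expressed $f$ through a system of
nonlinear integral equations. For $\Delta=1$ their answer is
\begin{equation}\label{GT}
\begin{gathered}
f=-J\ln2-T\int s(x)\ln(1+Y_1(x))\,dx,\qquad s(x)=\frac1{4\cosh(\pi x/2)},\\
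\ln Y_n=-\delta_{n1}\frac{2\pi J}{T}\,s+s*\ln\bigl[(1+Y_{n-1})(1+Y_{n+1})\bigr],
\qquad Y_0=0,\qquad \lim_{n\to\infty}\frac{\ln Y_n}{n}=\frac{2|h|}T\ .
\end{gathered}
\end{equation}
The derivation relies on the string hypothesis, which is known to fail for some
eigenstates \cite{EKS}. The later derivations by means of the quantum transfer
matrix \cite{Su,DV,Kl,KSS} rely instead on assumptions about its dominant
eigenvalue, the zeros of this eigenvalue and the exchange of two limits.

For the repulsive Bose gas the Yang--Yang formula was proved in \cite{DLP}.
For the XXZ chain the strongest result known to us is that of G\"ohmann,
Goomanee, Kozlowski and Suzuki \cite{GGKS}, who justified the quantum transfer
matrix method for sufficiently high temperature. The integral equations of that
method were analysed at low temperature in \cite{FGK}, and the unique
solvability of a class of finite systems similar to (\ref{GT}) was proved in
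\cite{HR}. To our knowledge, it has remained open whether (\ref{GT}), or its
analogue for any other interacting XXZ chain, gives the free energy at all
temperatures. We prove that it does, for every $\Delta\ne0$ and all real $J$
and $h$.

One step of our proof has a parallel in the work of Khoroshkin, Lebedev and Pakuliak
\cite{KLP} on the scaling limit of the elliptic algebra. There a half current
is the solution of a Riemann problem on a strip: it is analytic in the strip,
and the sum of its two boundary values is the total current. We treat the
logarithms of the eigenvalues of fused transfer matrices as half currents, on a
sequence of strips whose widths come from the Euclidean algorithm. Analyticity
in such strips was used to pass from functional relations to integral equations
in \cite{KP,KSS}. What we add is the choice of the total currents, rather than
the functions $Y_n$, as the unknowns. All kernels then become probability
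densities, although the equations of \cite{TS} have terms of both signs. This
gives a unique solution, analytic in $1/T$ along the whole real axis. The true
free energy is analytic as well, by a theorem of Araki \cite{A}. So it suffices
to compare two Taylor series at $T=\infty$, and no Trotter limit is needed.

Section 1 introduces the equations and states the main theorem, and Section 2
solves them. In Section 3 we express the solution at high temperature through
Wronskians. In Section 4 we identify it with the free energy and finish the
proof. Section 5 treats the antiferromagnet at low temperature. Two
computations are placed in the appendices.

\section{The Chain and Its Integral Equations}

\subsection{Local charges}

For even $N$, the rotation of every second spin by $\pi$ about the $z$ axis
replaces $(J,\Delta)$ by $(-J,-\Delta)$. We therefore assume $\Delta>0$ and
write $\Delta=\cos\gamma$, where $0\le\gamma<\pi/2$ or $\gamma\in i\RR_{>0}$.
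Put $\nu=\pi/\gamma>2$ if $\Delta<1$, and $\nu=\infty$ if $\Delta\ge1$. Let
$$
\vartheta(x)=\frac2\gamma\sinh\frac{\gamma x}2,\qquad \zeta=\frac{\vartheta'}{\vartheta},\qquad
R(x)=\begin{pmatrix}\vartheta(x+2i)&0&0&0\\0&\vartheta(x)&\vartheta(2i)&0\\
0&\vartheta(2i)&\vartheta(x)&0\\0&0&0&\vartheta(x+2i)\end{pmatrix},
$$
with $\vartheta(x)=x$ for $\gamma=0$, and let
$\overline R(x)=R(x)/\vartheta(x+2i)$. The transfer matrices
$\tau(u)=\tr_a\overline R_{a1}(u)\cdots\overline R_{aN}(u)$ commute with each
other and with $\Sigma$, and $\tau(0)$ is the cyclic shift. Define the charges
by
\begin{equation}\label{charges}
\ln\bigl(\tau(u)\tau(0)^{-1}\bigr)=-i\sum_{j\ge1}I_j\frac{u^j}{j!}\ ,
\qquad\mbox{so that}\qquad I_1=\frac{\gamma}{\sin\gamma}H\ .
\end{equation}
For $N>j+1$ the operator $I_j$ is self-adjoint and is the sum of the translates
of an operator which acts on $j+1$ consecutive sites and does not depend on $N$
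\cite{Lu,F}. For real $\beta_1,\dots,\beta_q$ and $\mu\ge0$ consider the
pressure
$$
P(\beta,\mu)=\lim_{N\to\infty}P_N(\beta,\mu),\qquad
P_N=\frac1N\ln\Tr\exp\Bigl(\mu\Sigma-\sum_{j=1}^q\beta_jI_j\Bigr).
$$
For $q=1$, $\beta_1=J\sin\gamma/(\gamma T)$ and $\mu=|h|/T$ we have $P=-f/T$.
We need two general facts.

\smallskip
(P1) The pressure of a translation invariant quantum spin chain with finite
range interaction is a real analytic function of the coupling constants
\cite{A}.

(P2) For fixed $\mu$ the functions $P_N$ are holomorphic in a common complex
neighbourhood of $\beta=0$ and converge there uniformly.
\smallskip

The second fact is the usual high temperature expansion. Expand
$\exp(-\sum\beta_jI_j)$ in the product state proportional to $\ee^{\mu\Sigma}$,
and group the monomials by the set of local terms they contain. This gives a
polymer gas in which a polymer of $m$ terms has weight at most
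$(\ee^{C|\beta|}-1)^m$. For small $|\beta|$ the criterion of \cite{KoP} shows
that the $P_N$ are holomorphic and uniformly bounded, and Vitali's theorem
applies.

\subsection{The Riemann problem on a strip}

For $|y|<w$ let $K_{w,y}$ be the convolution on $\RR$ with the function
$$
\frac{\cos(\pi y/2w)\,\cosh(\pi x/2w)}{w\,\bigl(\cosh(\pi x/w)+\cos(\pi y/w)\bigr)}\ ,
$$
and let $K_{w,\pm w}$ be the identity, also for $w=0$. The following is the
scalar form of the relation between half currents and total currents in
\cite[Section 4]{KLP}.

\st{Lemma 1}{Let $\ell$ be holomorphic near the strip $|\Im x|\le w$ and
bounded in it. Put $L(x)=\ell(x+iw)+\ell(x-iw)$ for $x\in\RR$. Then
$$
\ell(x+iy)+\ell(x-iy)=K_{w,y}L(x),\qquad x\in\RR,\quad |y|\le w\ .
$$
The operator $K_{w,y}$ is a convolution with a probability measure, and its
Fourier multiplier is $\cosh yk/\cosh wk$.}

Only the case $|y|<w$ needs a proof. Integrating
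$\ell(x')/\sinh(\pi(x'-z)/2w)$ over the boundary of the strip, we get
$$
\ell(z)=\frac1{4w}\int_{\RR}\frac{L(x')\,dx'}{\cosh(\pi(z-x')/2w)}\ ,\qquad|\Im z|<w\ .
$$
Add the values at $z=x\pm iy$. The resulting kernel is positive, and the choices
$\ell=1$ and $\ell=\ee^{ikx}$ give its mass and its Fourier transform.

\subsection{The equations}

Let first $\Delta<1$. A {\it label} is a pair $v=(n_v,y_v)$, and labels are
added componentwise. Put $\alpha_0=(0,-\nu)$, $\alpha_1=(1,1)$,
$w_r=|y_{\alpha_r}|$, and run the Euclidean algorithm
$$
m_r=\lfloor w_{r-1}/w_r\rfloor,\qquad \alpha_{r+1}=\alpha_{r-1}+m_r\alpha_r\ .
$$
If $w_r=0$ we put $m_r=\infty$ and stop. The numbers $y_{\alpha_r}$ alternate
in sign, and $w_{r+1}=w_{r-1}-m_rw_r<w_r$. The $r$-th {\it block} consists of
the labels
$$
v=\alpha_{r-1}+m\alpha_r,\quad 1\le m\le m_r,\qquad\mbox{for which}\qquad |y_v|=w_{r-1}-mw_r\ .
$$
The labels of the first block are denoted by $v_n=(n,n-\nu)$. For $\Delta\ge1$
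there is only the first block. It consists of symbols $v_n$, $n\ge1$, with
$n_{v_n}=n$, $n_{\alpha_1}=w_1=1$ and $v_n\pm\alpha_1=v_{n\pm1}$.

We call $\alpha_1$ and $v_1$ the {\it boundary labels}. The elements of the
blocks other than $v_1$ are called {\it nodes}. They form an infinite sequence
along which $n_v$ increases strictly. For a node $v$ of the $r$-th block we
always write $\alpha=\alpha_r$. Then $v+\alpha$ is the next node, each of
$v-\alpha$ and $\alpha$ is an earlier node or a boundary label, and
\begin{equation}\label{lengths}
n_{v\pm\alpha}=n_v\pm n_\alpha,\qquad n_{v-\alpha}\ge1,\qquad n_\alpha\ge1\ .
\end{equation}
For $r\ge2$ the label $\alpha$ is the last node of the block $r-1$.

The unknowns are bounded real Borel functions $L_v$ on $\RR$, one for each node.
Given a function $g$, put
$$
\ell_v=\tfrac12K_{w_r,0}L_v,\qquad \ell_{v_1}=g,\qquad\ell_{\alpha_1}=0,
\qquad K_v=K_{w_{r-1},y_v}\ .
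$$
The equations are
\begin{equation}\label{T}
\ee^{L_v}=\ee^{\ell_{v+\alpha}+\ell_{v-\alpha}}+\ee^{K_vL_\alpha},
\end{equation}
where $K_vL_\alpha$ is read as $0$ in the first block. The magnetic field
enters through the condition
\begin{equation}\label{growth}
\sup_x|L_v(x)-2\mu n_v|=o(n_v),\qquad n_v\to\infty\ .
\end{equation}

Finally, let $dm(k)=dk/2\pi$ for $\Delta\le1$. For $\Delta>1$ let $dm$ give the
mass $|\gamma|/2\pi$ to each point of $|\gamma|\ZZ$. Put
\begin{equation}\label{defs}
\hat a_n(k)=\frac{\sinh(\nu-n)k}{\sinh\nu k},\qquad
s(x)=\int\frac{\ee^{ikx}\,dm(k)}{2\cosh k},\qquad
\omega(x)=\int\frac{\hat a_1(k)\,\ee^{ikx}\,dm(k)}{2\cosh k},
\end{equation}
where $\hat a_n=\ee^{-n|k|}$ for $\nu=\infty$. For $\Delta\le1$ the function $s$
is the one in (\ref{GT}).

\st{Theorem 2}{Let $\Delta>0$, $\mu\ge0$, $\beta_1,\dots,\beta_q\in\RR$, and
$B=\sum_j\beta_j\partial_x^{\,j-1}$. The system {\rm(\ref{T}), (\ref{growth})}
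with $g=-2\pi Bs$ has exactly one solution, and
\begin{equation}\label{main}
P(\beta,\mu)=\ell_{v_2}(0)+2\pi\,(B\omega)(0)\ .
\end{equation}
For $q=1$ and fixed $\mu$, the pressure extends holomorphically to the strip
$|\Im\beta_1|<1/(8s(0))$.}

{\bf Remarks.}

{\bf 1.} For $\Delta\ge1$ put $L_{v_{n+1}}=\ln(1+Y_n)$. Then (\ref{T}) is the
system of \cite{G,T1}. For $\Delta=1$ we have $2\pi\omega(0)=\ln2$, and
(\ref{main}) becomes (\ref{GT}).

{\bf 2.} For $\Delta<1$ the system (\ref{T}) is an integral form of the
functional relations of \cite{KSS}. In Appendix A it is brought to the form of
\cite{TS}. Irrational $\nu$ needs no separate treatment.

{\bf 3.} On a non-rigorous level, ensembles with $q>1$ were treated by the
quantum transfer matrix in \cite{Po,FE}.

\section{Solution of the Integral Equations}

\subsection{The comparison principle}

Write (\ref{T}) as $L=F_g(L)$. By Lemma 1 the map $F_g$ is nondecreasing in $L$
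and in $g$. In this subsection $g$ need only be bounded above, and it may take
the value $-\infty$.

\st{Lemma 3}{Let $L\le F_g(L)$, $L'\ge F_{g'}(L')$ and $g\le g'$. Put
$\delta_v=\sup_x\max(L_v-L'_v,0)$. Then
$$
\sup_v\,\delta_v/n_v\le\limsup_{n_v\to\infty}\,\delta_v/n_v\ .
$$}

To prove this, set $\delta=0$ on the boundary labels. All operators $K$ are
averages, so
$$
\delta_v\le\max\bigl\{\tfrac12(\delta_{v+\alpha}+\delta_{v-\alpha}),\ \delta_\alpha\bigr\}.
$$
Suppose that the supremum $c$ exceeds the upper limit. Then $c>0$, and $c$ is
attained. Let $v$ be the first node with $\delta_v=cn_v$. We have
$\delta_{v+\alpha}\le cn_{v+\alpha}$, $\delta_{v-\alpha}<cn_{v-\alpha}$ and
$\delta_\alpha<cn_v$. By (\ref{lengths}) this gives $\delta_v<cn_v$, a
contradiction.

\subsection{Existence and analyticity}

Let $[n]=\sinh n\mu/\sinh\mu$, with $[n]=n$ for $\mu=0$. Since
$[n]^2=[n+n'][n-n']+[n']^2$, the constants $\overline L_v=2\ln[n_v]$ solve
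(\ref{T}), (\ref{growth}) for $g=0$.

\st{Proposition 4}{Let $g$ be a bounded real Borel function.

$(i)$ The system {\rm(\ref{T}), (\ref{growth})} has exactly one solution.

$(ii)$ The solutions for two values $\mu$, $\mu'$ satisfy
$|L_v-L'_v|\le2n_v|\mu-\mu'|$.

$(iii)$ Let $g=g_\lambda$ be a polynomial in $\lambda$ whose coefficients are
bounded real Borel functions. Then $\ell_{v_2}(0)$ extends holomorphically in
$\lambda$ to the connected component of the set
$\{\lambda:\ \sup_x|\Im g_\lambda|<\pi/4\}$ which contains $\RR$.}

Uniqueness and $(ii)$ follow from Lemma 3. Let $C=2\sup|g|$. Then
$F_g(\overline L+C)\le\overline L+C$ and $F_g(\overline L-C)\ge\overline L-C$.
Hence the iterates of $\overline L+C$ decrease, those of $\overline L-C$
increase, and all of them stay between $\overline L-C$ and $\overline L+C$. By
dominated convergence both pointwise limits solve (\ref{T}), (\ref{growth}), so
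they coincide. This proves $(i)$. It also shows that the iterates of
$\overline L$ converge to the solution.

To prove $(iii)$, let $|\Im g_\lambda|\le\delta/2$ with $\delta<\pi/2$. If
$|\Im L_v|\le\delta$ for all $v$, then both terms on the right of (\ref{T}) lie
in the convex sector $|\arg z|\le\delta$. So does their sum, and its modulus is
at least $\cos\delta$ times the sum of their moduli. With the principal branch
of the logarithm, $F_{g_\lambda}(L)$ therefore again has bounded components
whose imaginary parts are at most $\delta$ in modulus. Thus the iterates of
$\overline L$ are defined and holomorphic in $\lambda$ on the set in question.
The corresponding values $\ell_{v_2}(0)$ lie in the strip $|\Im z|<\pi/4$, and
so they form a normal family. They converge for real $\lambda$, and by Vitali's
theorem they converge on the whole component.

\section{Wronskians at High Temperature}

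Throughout this section and Subsection 4.1 we fix $\mu>0$.

\subsection{The Wronskian relation}

Let $\Gamma=(2\pi i/\gamma)\ZZ$ and $z=\ee^{\gamma x}$. For $\gamma=0$ let
$\Gamma=0$ and $z=x$. The coordinate $z$ embeds $\CC/\Gamma$ into the Riemann
sphere $X$. Translations of $x$ extend to automorphisms of $X$ which fix the
point $z=\infty$. As $\nu>2$, we can choose a disc $U=\{|x|<\epsilon\}$ with
$\epsilon<1/2$ such that the discs $\overline U+2im+\gamma'$, where $m=0,1,2$
and $\gamma'\in\Gamma$, are pairwise disjoint.

Let ${\cal A}$ be the Banach space, with the supremum norm, of functions which
are continuous on $X\setminus U$, holomorphic inside it, and vanish at $\infty$.
For $Q_\pm\in1+{\cal A}$ put
$$
W_n(x)=\frac{\ee^{n\mu}Q_+(x+in)Q_-(x-in)-\ee^{-n\mu}Q_+(x-in)Q_-(x+in)}{2\sinh\mu}\ .
$$
As is well known (see \cite{KLWZ}), the Pl\"ucker relation for $2\times2$
determinants gives
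\begin{equation}\label{Hirota}
W_n(x+i)W_n(x-i)=W_{n+1}(x)W_{n-1}(x)+W_1(x+in)W_1(x-in)\ .
\end{equation}

\st{Proposition 5}{For small $\varphi\in{\cal A}$ the equation
\begin{equation}\label{Wr}
W_1(x)=\exp\tfrac12\bigl(\varphi(x+i)-\varphi(x-i)\bigr)
\end{equation}
has a unique solution $Q_\pm\in1+{\cal A}$ close to $1$. This solution depends
holomorphically on $\varphi$.}

The difference of the two sides of (\ref{Wr}) lies in the space ${\cal B}$
defined like ${\cal A}$, but with the two discs $U\pm i$ removed. By the
theorems of Cauchy and Liouville, the map
$(\psi,\psi')\mapsto\psi(x+i)+\psi'(x-i)$ is an isomorphism
${\cal A}\oplus{\cal A}\to{\cal B}$. The differential of $2\sinh\mu\,W_1$ at
$Q_\pm=1$ is
$$
(q_+,q_-)\mapsto(\ee^\mu q_+-\ee^{-\mu}q_-)(x+i)+(\ee^\mu q_--\ee^{-\mu}q_+)(x-i)\ .
$$
It is invertible because $\mu\ne0$, and the implicit function theorem applies.

\smallskip
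For this solution we define
$$
t_n(x)=W_n(x)\exp\tfrac12\bigl(\varphi(x-in)-\varphi(x+in)\bigr),\qquad
\rho(x)=\ee^{\varphi(x-i)-\varphi(x+i)},\qquad {\cal P}(\varphi)=\ln t_2(0)\ .
$$
The function ${\cal P}$ is holomorphic near $\varphi=0$. The function $t_n$ is
holomorphic outside the discs $\overline U\pm in$, and $t_2(\infty)=2\cosh\mu$.
For $n=2$ the relation (\ref{Hirota}) becomes
\begin{equation}\label{t2}
t_2(x+i)\,t_2(x-i)-\rho(x)=t_3(x)\ .
\end{equation}

\subsection{From Wronskians to the integral equations}

Let $\varphi_\beta\in{\cal A}$ be the function $-iB\zeta$ minus its value at
$\infty$.

\st{Proposition 6}{For small real $\beta_1,\dots,\beta_q$, the number
${\cal P}(\varphi_\beta)$ equals the right hand side of {\rm(\ref{main})}.}

We use the functions $a_n$ and $c_v$ of Appendix B. For
$\varphi=\varphi_\beta$,
\begin{equation}\label{W1}
W_1=\exp(-\pi Ba_1),\qquad {\cal P}(\varphi_\beta)=\ln W_2(0)+\pi(Ba_2)(0)\ .
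\end{equation}
Put $W_{v_n}=W_n$. If $\nu<\infty$, then $Q_\pm$ have the period $2i\nu$, and
this is a special case of the definition
$$
W_v(x)=\frac{\ee^{n\mu}Q_+(x'+iy)Q_-(x'-iy)-\ee^{-n\mu}Q_+(x'-iy)Q_-(x'+iy)}{2\sinh\mu},
\qquad v=(n,y),\quad x'=x+i\nu\ .
$$
In particular $W_{\alpha_1}(x)=W_1(x+i\nu)$. The Pl\"ucker relation for the four
vectors $(\ee^{n\mu/2}Q_+(x'+iy),\ \ee^{-n\mu/2}Q_-(x'+iy))$ with
$(n,y)=\pm v\pm\alpha$ reads
\begin{equation}\label{Pl}
W_v(x+iy_\alpha)W_v(x-iy_\alpha)=W_{v+\alpha}(x)W_{v-\alpha}(x)
+W_\alpha(x+iy_v)W_\alpha(x-iy_v)\ .
\end{equation}
For the first block, and for every $\nu$, we use (\ref{Hirota}) instead.

{\it Reality.} Write $Q^*(x)=\overline{Q(\bar x)}$. Since $W_1^*=W_1$, the pair
$(Q_-^*,Q_+^*)$ also satisfies (\ref{Wr}). Evaluating this equation at $\infty$
gives $Q_+^*(\infty)Q_-^*(\infty)=1$. Put $c=Q_-^*(\infty)$, a number close to
$1$. By the uniqueness in Proposition 5, $Q_-^*=cQ_+$ and $Q_+^*=c^{-1}Q_-$.
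Hence $W_v^*=W_v$ for all $v$.

{\it Absence of zeros.} Let $v$ be a node of the $r$-th block and
$|\Im x|\le w_r$. If $\nu<\infty$, then $|y_v|+w_r\le\nu-1$. Indeed, this sum
equals $\nu-n+1$ with $n\ge2$ for $r=1$, and it is at most $w_{r-1}\le1$ for
$r\ge2$. So all arguments of $Q_\pm$ in $W_v(x)$ are at distance at least $1$
from $\Gamma$. The same is evident for $\nu=\infty$. If
$\|Q_\pm-1\|\le\delta$, we get
$$
\bigl|W_v(x)/[n_v]-1\bigr|\le(2\delta+\delta^2)\coth\mu\ .
$$
For small $\beta$ this is less than $1/2$, for all nodes at once.

{\it The Riemann problems.} It follows that the functions
$$
\ell_v=\ln W_v+\pi Bc_v
$$
are holomorphic near the strips $|\Im x|\le w_r$ and real on $\RR$, and that
$\ell_v-\ln[n_v]$ is bounded in these strips uniformly in $v$. On the boundary
labels the same formula gives, by (\ref{W1}) and (\ref{B3}),
$\ell_{v_1}=-2\pi Bs=g$ and, if $\nu<\infty$, $\ell_{\alpha_1}=0$. Put
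$L_v(x)=\ell_v(x+iw_r)+\ell_v(x-iw_r)$. These functions are real on $\RR$ and
satisfy (\ref{growth}). By Lemma 1,
$$
\ell_v=\tfrac12K_{w_r,0}L_v,\qquad
\ell_\alpha(x+iy_v)+\ell_\alpha(x-iy_v)=K_vL_\alpha(x)\quad(r\ge2)\ .
$$
The second formula is valid because $\alpha$ is a node of the block $r-1$ and
$|y_v|\le w_{r-1}$. Now multiply (\ref{Hirota}) or (\ref{Pl}) by
$\exp\pi B(c_{v+\alpha}+c_{v-\alpha})$. By (\ref{B1}) and (\ref{B2}) the result
is (\ref{T}). Thus $L$ is the solution of Proposition 4. Finally, (\ref{W1}) and
(\ref{B3}) give
$$
{\cal P}(\varphi_\beta)=\ell_{v_2}(0)+\pi B(a_2-c_{v_2})(0)
=\ell_{v_2}(0)+2\pi(B\omega)(0)\ .
$$

\section{Identification with the Free Energy}

\subsection{The quantum transfer matrix}

The relation (\ref{t2}) determines $t_2$. The integral equation (\ref{Tak})
below is the one found by Takahashi \cite{T2}, see also \cite{TSK}.

\st{Lemma 7}{For small $\varphi$, the function $t=t_2$ is the only function
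with the following properties. It is continuous on $X$ with the discs $U\pm2i$
removed and holomorphic inside this set; $t(\infty)=2\cosh\mu$; $|t|\ge1$ on
$\overline U$; and $t(x+i)t(x-i)-\rho(x)$ extends holomorphically from the
circles $\partial U\pm i$ to the discs $U\pm i$.}

The function $t_2$ has these properties by (\ref{t2}) and the choice of $U$. For
any such $t$, the difference $t(y\pm2i)-(\rho(y\pm i)-1)/t(y)$ extends
holomorphically from $\partial U$ to $U$. So the Cauchy formula on $X$ takes the
form
\begin{equation}\label{Tak}
t(x)=2\cosh\mu+\sum_\pm\frac1{2\pi i}\oint_{\partial U}
\frac{\rho(y\pm i)-1}{t(y)}\ \frac{dz(y\pm2i)}{z(x)-z(y\pm2i)}\ .
\end{equation}
The kernel is bounded for $x\in\overline U$. Hence two such functions satisfy
$$
\max_{\overline U}|t-\tilde t|\le C\|\varphi\|\max_{\overline U}|t-\tilde t|\ ,
$$
and they coincide if $\varphi$ is small.

\smallskip
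Fix $M\ge1$. For ${\bf u}=(u_1,\dots,u_M)\in\CC^M$ close to $0$ put
$$
Z_N({\bf u})=\Tr\ \ee^{\mu\Sigma}\prod_{l=1}^M\tau(u_l)\tau(0)^{-1},\qquad
A(x)=\prod_{l=1}^M\vartheta(x+u_l),\qquad A_0(x)=\vartheta(x)^M,
$$
and let $\varphi_{\bf u}\in{\cal A}$ be the function $\ln(A/A_0)$ minus its
value at $\infty$.

\st{Proposition 8}{As $N\to\infty$, the functions $N^{-1}\ln Z_N({\bf u})$
converge to ${\cal P}(\varphi_{\bf u})$ uniformly in a neighbourhood of
${\bf u}=0$.}

Let $t_b$ denote the transposition in the space $b$. We have
$\tau(0)^{-1}=\tr_b\overline R{}^{t_b}_{b1}(0)\cdots\overline R{}^{t_b}_{bN}(0)$.
Taking the traces over the sites of the chain first, we obtain the usual formula
\cite{Su,Kl}
$$
Z_N({\bf u})=\tr\,{\bf t}(0)^N,\qquad
{\bf t}(x)=\tr_0\ \ee^{\mu\sigma^z_0}\prod_{l=1}^M
\overline R_{0a_l}(x+u_l)\,\overline R{}^{t_{b_l}}_{0b_l}(-x)\ .
$$
A shift of $x$ by $2\pi i/\gamma$ conjugates every factor by $\sigma_0^z$, and
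the factors have limits at the points of $X$ outside $\CC/\Gamma$. So
${\bf t}(x)$ is a rational function on $X$. Its poles lie in the discs $U\pm2i$,
and ${\bf t}(\infty)$ does not depend on ${\bf u}$.

One checks directly that
$R^{t_b}_{0b}(-x)=-\sigma^y_bR_{0b}(x-2i)\sigma^y_b$. Therefore ${\bf t}(x)$ is
conjugate, by a constant matrix, to ${\sf T}(x)/(A(x+2i)A_0(x-2i))$, where
$$
{\sf T}(x)=\tr_0\ \ee^{\mu\sigma^z_0}\prod_{l=1}^{2M}R_{0l}(x-\xi_l),\qquad
(\xi_1,\dots,\xi_{2M})=(-u_1,2i,\dots,-u_M,2i)\ .
$$
We use two classical properties of the inhomogeneous six-vertex transfer matrix
\cite{KS,KR}. The matrices ${\sf T}(x)$ commute, and they satisfy the first
fusion relation
$$
{\sf T}(x){\sf T}(x-2i)=\Phi(x+2i)\Phi(x-2i)+\Phi(x){\sf T}^{(2)}(x),\qquad
\Phi(x)=\prod_l\vartheta(x-\xi_l),
$$
with an entire matrix function ${\sf T}^{(2)}$. The first term on the right is
the quantum determinant. In our case $\Phi(x)=A(x)A_0(x-2i)$, and the relation
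becomes
\begin{equation}\label{fus}
{\bf t}(x+i)\,{\bf t}(x-i)-\rho(x)=\frac{E(x)}{A(x+3i)A_0(x-3i)}\ ,
\end{equation}
where $E$ is entire and $\rho$ corresponds to $\varphi_{\bf u}$. The right hand
side is holomorphic on $\overline U\pm i$.

For ${\bf u}=0$ we have $\tr{\bf t}(0)^N=(2\cosh\mu)^N$ for all $N\ge1$. Hence
${\bf t}(0)$ has the simple eigenvalue $2\cosh\mu$, and all its other
eigenvalues vanish. For small ${\bf u}$ it thus has one simple eigenvalue of
modulus greater than $3/2$, while the others have modulus less than $1$. The
rank one spectral projector of the first eigenvalue is holomorphic in ${\bf u}$
and commutes with ${\bf t}(x)$. Let $\Lambda(x)$ be the eigenvalue of
${\bf t}(x)$ on its image. Then $N^{-1}\ln Z_N\to\ln\Lambda(0)$ uniformly in
${\bf u}$, and $\Lambda$ satisfies (\ref{fus}) with a scalar function $E$.

It remains to check that Lemma 7 applies to $\Lambda$. At ${\bf u}=0$ we have
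$\rho=1$ and $\Lambda(0)\ne0$, so (\ref{fus}) shows that $\Lambda$ has no poles
at $\pm2i$. It is then the constant $2\cosh\mu$. By continuity, $|\Lambda|\ge1$
on $\overline U$ for small ${\bf u}$. The number $\Lambda(\infty)$ is an
eigenvalue of the fixed matrix ${\bf t}(\infty)$ and is continuous in ${\bf u}$,
so it remains equal to $2\cosh\mu$. Thus $\Lambda=t_2$, and the proposition is
proved.

\subsection{Proof of Theorem 2}

Existence and uniqueness were proved in Proposition 4. Let $\mu>0$, fix real
$\beta_1,\dots,\beta_q$, and put $\beta_j(\lambda)=\lambda^j\beta_j$. Take any
$M\ge q$ and set $\beta_j=0$ for $j>q$. By Newton's identities there is
${\bf u}\in\CC^M$ with
$$
\sum_{l=1}^Mu_l^j=-i\,j!\,\beta_j,\qquad 1\le j\le M\ .
$$
From (\ref{charges}) and the Taylor expansion of $\ln\vartheta(x+u)$ in $u$ we
get, for $\lambda\to0$ and fixed $N$,
$$
\prod_l\tau(\lambda u_l)\tau(0)^{-1}=\exp\Bigl(-\sum_j\beta_j(\lambda)I_j\Bigr)+O(\lambda^{M+1}),
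\qquad
\varphi_{\lambda{\bf u}}=\varphi_{\beta(\lambda)}+O(\lambda^{M+1})\ .
$$
So $N^{-1}\ln Z_N(\lambda{\bf u})$ and $P_N(\beta(\lambda),\mu)$ have the same
Taylor coefficients in $\lambda$ up to the order $M$. By Proposition 8 and
(P2), both sequences converge uniformly on a disc around $\lambda=0$, and hence
their Taylor coefficients converge. Therefore
$$
P(\beta(\lambda),\mu)={\cal P}(\varphi_{\beta(\lambda)})+O(\lambda^{M+1})\ .
$$
Both functions are analytic at $\lambda=0$ and do not depend on $M$, so they are
equal for small $\lambda$. By Proposition 6, formula (\ref{main}) holds at the
point $\beta(\lambda)$ for small real $\lambda$.

The left hand side of (\ref{main}) is real analytic in $\lambda\in\RR$ by (P1),
and the right hand side is real analytic by Proposition 4 $(iii)$. So
(\ref{main}) holds for $\lambda=1$. The case $\mu=0$ follows, since $P$ is
Lipschitz in $\mu$ and so is $\ell_{v_2}(0)$, by Proposition 4 $(ii)$. The last
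assertion of the theorem is Proposition 4 $(iii)$ for $g=-2\pi\beta_1s$, because
$|s(x)|\le s(0)$.

\section{The Antiferromagnet at Low Temperature}

Conformal field theory predicts the term $-\pi cT^2/(6v_F)$ in the free energy
\cite{Af,BCN}. For the isotropic antiferromagnet $c=1$ and $v_F=\pi J/2$. This
term was obtained from (\ref{GT}) by a formal computation with dilogarithms, see
\cite{Ba}. Lemma 3 allows us to justify that computation.

\st{Proposition 9}{For $\Delta=1$, $J>0$ and $h=0$,
$$
f=-J\ln2-\frac{T^2}{3J}+o(T^2),\qquad T\to0\ .
$$}

Write $L_n=L_{v_n}$, $\ell_n=s*L_n$ for $n\ge2$, and $G=\ee^{\ell_1}=\ee^g$. The
equations are $L_n=\ln(1+\ee^{\ell_{n-1}+\ell_{n+1}})$. The constants
$2\ln(n-1)$ solve them for $G=0$,and the constants $2\ln n$ solve them for $G=1$. By monotone iteration and Lemma 3,
for every Borel function $0\le G\le1$ there is a unique solution with
(\ref{growth}). It is nondecreasing in $G$ and satisfies
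\begin{equation}\label{bounds}
2\ln(n-1)\le L_n\le2\ln n,\qquad L_2\le3G\ .
\end{equation}
If a sequence of functions $G$ converges pointwise, then so do the solutions.
Indeed, by Fatou's lemma their upper limit is a subsolution and their lower limit
is a supersolution of the limiting system, and Lemma 3 applies.

Let $b=J/T$, so that $g=-2\pi bs$. By uniqueness $L_2$ is even, and hence
$$
b\,\ell_2(0)=\frac1\pi\int_0^\infty|g(x)|\,L_2(x)\,dx\ .
$$
Substitute $x=\xi+\frac2\pi\ln\pi b$. Then $g\to-\ee^{-\pi\xi/2}$ as
$b\to\infty$, and for $x>0$ we have
$\frac12\ee^{-\pi\xi/2}\le|g|\le\ee^{-\pi\xi/2}$. By (\ref{bounds}) and
dominated convergence,
\begin{equation}\label{kink}
\lim_{b\to\infty}b\,\ell_2(0)=\frac1\pi\int_{\RR}\ee^{-\pi\xi/2}L_2(\xi)\,d\xi\ ,
\end{equation}
where from now on $L$ is the solution with $\ell_1=-\ee^{-\pi\xi/2}$.

This solution is smooth. Comparison with its translates shows that $L_n$ is
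nondecreasing in $\xi$, with limits $2\ln(n-1)$ and $2\ln n$ at $\mp\infty$. Put
$\eta_n=\ell_{n-1}+\ell_{n+1}$ and
$$
\Psi(Y)=\int_0^Y\Bigl(\frac{\ln(1+t)}t-\frac{\ln t}{1+t}\Bigr)dt,\qquad
\Psi(\infty)=\frac{\pi^2}3\ .
$$
The substitution $t=\ee^{\eta_n}$ gives
$$
\int_{\RR}(\eta_n'L_n-\eta_nL_n')\,d\xi=\Psi(n^2-1)-\Psi((n-1)^2-1)\ .
$$
Sum these identities over $2\le n\le M$. For $n,m\ge2$ we have
$\int\ell_n'L_m=\int L_n'\ell_m$, because $s$ is even, $L_n'$ is integrable and
$L_m$ is bounded. So the inner terms cancel, and
$$
\Psi(M^2-1)=\int(\ell_1'L_2-\ell_1L_2')\,d\xi
+\int(\ell_{M+1}'L_M-\ell_{M+1}L_M')\,d\xi\ .
$$
The functions $L_M$ and $\ell_{M+1}$ have size $O(\ln M)$ and total variation
$O(1/M)$, so the last integral tends to zero. By (\ref{bounds}) the product
$\ell_1L_2$ vanishes at $\pm\infty$. After integration by parts the first
integral is therefore $\pi\int\ee^{-\pi\xi/2}L_2\,d\xi$. Hence the limit
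(\ref{kink}) equals $1/3$. Since $-f/T=b\ln2+\ell_2(0)$ by Theorem 2, the
proposition follows.

\section{Discussion}

We end with some questions which the above arguments leave open.

Theorem 2 concerns the pressure. It says nothing about the shape of individual
solutions of the Bethe equations, and it is not a proof of the string
hypothesis. The ensembles considered contain only finitely many local charges.
The charges built from higher spin transfer matrices should give source terms at
the other nodes, but (P1) does not cover them.

The computation of Section 5 should extend to $|\Delta|<1$. For irrational $\nu$
the total variation of $L_v$ no longer tends to zero along the nodes, so the
remainder needs a finer estimate.

The results of Section 2 apply to the XYZ chain, with finite $\nu$, periodic $g$
and $\mu=0$. What is missing is an analogue of Lemma 7, because on an elliptic
curve there is no point at infinity to fix the constant in (\ref{Tak}). It would
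also be interesting to carry the method over to chains of higher rank and to the
Hubbard model.

\appendix

\section{The Takahashi--Suzuki Form of the Equations}

Number the nodes by $j=1,2,\dots$. If $v$ is the $j$-th node, put
$$
\ln Y_j=\ell_{v+\alpha}+\ell_{v-\alpha}-K_vL_\alpha,\qquad
{\cal L}_j=L_v-K_vL_\alpha\ .
$$
The families $L$ and ${\cal L}$ determine each other, and (\ref{T}) says that
${\cal L}_j=\ln(1+Y_j)$. Let $S_r=\frac12K_{w_r,0}$ and
$D_r=S_{r+1}K_{w_r,w_r-w_{r+1}}$. Fix the block $r$, and put
$\chi_v=S_rK_{w_{r-1},y_v}L_\alpha$ for $v=\alpha_{r-1}+m\alpha$,
$0\le m\le m_r+1$; for $r=1$ put $\chi_v=0$. The Fourier multipliers of Lemma 1
show that $\chi_{v+\alpha}+\chi_{v-\alpha}=K_vL_\alpha$. Hence
$\ln Y_j=(\ell-\chi)_{v+\alpha}+(\ell-\chi)_{v-\alpha}$.

For the $j$-th node $v$, lying in this block, $(\ell-\chi)_v=S_r{\cal L}_j$. The
two labels adjacent to the block are treated with the identity
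$S_rK_{w,w_r}=\frac12K_{w,0}$. If the $j$-th node is the first one of the block
and $r\ge2$, then $(\ell-\chi)_{v-\alpha}=-S_r{\cal L}_{j-1}$. If it is the last
one, then $(\ell-\chi)_{v+\alpha}=D_r{\cal L}_j+S_{r+1}{\cal L}_{j+1}$. Therefore
$$
\ln Y_j=\varepsilon_jS_r{\cal L}_{j-1}+
\begin{cases}S_r{\cal L}_{j+1},&j\ \mbox{is not the last node of its block},\\
D_r{\cal L}_j+S_{r+1}{\cal L}_{j+1},&j\ \mbox{is the last node of its block}.\end{cases}
$$
Here $\varepsilon_j=-1$ for the first node of a block with $r\ge2$,
$\varepsilon_j=1$ otherwise, and for $j=1$ the first term is replaced by $g$.
These are the equations of \cite{TS}. For rational $\nu$ the last block has
$w_r=0$ and its equations contain no integration; in \cite{TS} it is replaced by
finitely many closing relations.

\section{Fourier Harmonics}

For $0<n<2\nu$ we have the standard formula
$$
a_n(x)=\frac i{2\pi}\bigl(\zeta(x+in)-\zeta(x-in)\bigr)
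=\int\hat a_n(k)\,\ee^{ikx}\,dm(k),\qquad x\in\RR\ .
$$
The first expression defines $a_n$ for complex $x$. For a node or a boundary
label put $c_v(x)=\int\hat c_v(k)\,\ee^{ikx}\,dm(k)$, where
$$
\hat c_v=-\tanh k\ \frac{\cosh y_vk}{\sinh\nu k}\quad(\nu<\infty),\qquad
\hat c_{v_n}=-\tanh|k|\ \ee^{-n|k|}\quad(\nu=\infty)\ .
$$
The functions $c_v$ are real on $\RR$. In the strip $|\Im x|\le\nu-1-|y_v|$, or
$|\Im x|\le n-1$ for $\nu=\infty$, the integrand is at most $C\ee^{-|k|}$ in
modulus. So $c_v$ is holomorphic near this strip, and each of its derivatives is
bounded there uniformly in $v$.

The addition formulas for the hyperbolic functions give, for the nodes of the
first block,
\begin{equation}\label{B1}
c_{v_n}(x+i)+c_{v_n}(x-i)=c_{v_{n+1}}+c_{v_{n-1}}=a_{n+1}-a_{n-1}
=a_1(x+in)+a_1(x-in),
\end{equation}
where $v_{n+1}$ stands for $v_n+\alpha_1$ and the last equality follows from the
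expression through $\zeta$. For the nodes of the other blocks they give
\begin{equation}\label{B2}
c_v(x+iy_\alpha)+c_v(x-iy_\alpha)=c_{v+\alpha}+c_{v-\alpha}
=c_\alpha(x+iy_v)+c_\alpha(x-iy_v)\ .
\end{equation}
Finally, $\hat a_n-\hat c_{v_n}=\hat a_{n-1}/\cosh k$ with $\hat a_0=1$, and for
$\nu<\infty$ we have $\hat c_{\alpha_1}=\hat a_{\nu+1}$ and
$a_{\nu+1}(x)=a_1(x+i\nu)$. Hence
\begin{equation}\label{B3}
a_1-c_{v_1}=2s,\qquad a_2-c_{v_2}=2\omega,\qquad c_{\alpha_1}(x)=a_1(x+i\nu)\ .
\end{equation}

\end{document}
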